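\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kg}{\mathfrak g}
\newcommand{\kt}{\mathfrak t}
\newcommand{\co}{\mathcal O}
\newcommand{\xx}{\mathcal X}
\newcommand{\bz}{\mathbf Z}
\newcommand{\bc}{\mathbf C}
\newcommand{\ba}{\mathbf A}
\newcommand{\ql}{\mathbf Q_\ell}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}

\title{\bf On a Lefschetz theorem for affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the affine Springer fiber of any element of $t^d\kg[\![t]\!]$ has the homotopy groups and the homology of the ambient affine flag variety in degrees below $2d(h^\vee-1)$, and that this bound is optimal for every simple group and every $d$. The purity conjecture of Goresky, Kottwitz and MacPherson follows in these degrees, and so does a computation of the first homotopy groups of compactified Jacobians.
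\end{abstract}

\section{The main theorem}

Let $k$ be an algebraically closed field, and put $F=k(\!(t)\!)$ and $\co=k[\![t]\!]$. Let $G$ be an almost simple, simply connected group over $k$, with Lie algebra $\kg$ and dual Coxeter number $h^\vee$. Choose a parahoric subgroup $P\subset G(F)$, and let $\xx=G(F)/P$ be the corresponding affine flag variety. An element $\gamma\in\kg(F)$ has the \emph{affine Springer fiber}
$$
\xx_\gamma=\{gP\in\xx\mid \Ad(g^{-1})\gamma\in\mathrm{Lie}(P)\}.
$$
Both spaces are increasing unions of projective varieties. Their $\ell$-adic homology, and their topology when $k=\bc$, are defined by passing to the direct limit.

The homology of $\xx$ is known from the Bruhat decomposition. That of $\xx_\gamma$ is not known in general. As $\gamma$ tends to $0$, the fiber $\xx_\gamma$ contains larger and larger Schubert varieties, but the rest of it can be very complicated. We ask in which degrees this remainder is invisible.

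A pair of spaces $(Y,A)$ is \emph{$\nu$-connected} if every map $(D^i,\partial D^i)\to(Y,A)$ with $i\le\nu$ can be deformed into $A$ relative to $\partial D^i$. The maps induced by $A\subset Y$ on homotopy groups and on integral homology are then bijective in degrees $<\nu$ and surjective in degree $\nu$.

\begin{thm}[Lefschetz theorem]\label{main}
Let $d\ge1$ be an integer, let $\gamma\in t^d\kg(\co)$, and put $\nu=2d(h^\vee-1)$.
\begin{enumerate}
\item[(i)] If $k=\bc$, the pair $(\xx,\xx_\gamma)$ is $\nu$-connected.
\item[(ii)] For any $k$ and any prime $\ell$ invertible in $k$, the map $H_i(\xx_\gamma,\ql)\to H_i(\xx,\ql)$ is bijective for $i<\nu$ and surjective for $i=\nu$.
\item[(iii)] Suppose that $k=\bc$, that $P$ is an Iwahori subgroup, and that $t^{-d}\gamma$ is regular semisimple modulo $t$. Then $H_\nu(\xx_\gamma,\bz)\to H_\nu(\xx,\bz)$ is not injective.
\end{enumerate}
\end{thm}

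Parts (i) and (ii) put no regularity condition on $\gamma$. They are invariant under conjugation by $G(F)$, so over $\bc$ they apply to every regular semisimple element whose root valuations are all at least $d$. Theorem \ref{frac} below is a version for fractional valuations.

The inclusion $\xx_\gamma\subset\xx$ commutes with Frobenius when the data are defined over a finite field, and $\xx$ is paved by affine spaces. Part (ii) therefore has the following consequence.

\begin{cor}\label{purity}
Let $G$ be split over $\mathbf F_q$, let $P$ be defined over $\mathbf F_q$, and let $\gamma\in t^d\kg(\mathbf F_q[\![t]\!])$. For $i<2d(h^\vee-1)$, the group $H_i(\xx_{\gamma},\ql)$ is zero if $i$ is odd, and is a finite sum of copies of $\ql(i/2)$ if $i$ is even.
\end{cor}

For the second consequence, let $\Gamma$ be an integral projective rational curve over $\bc$ with exactly one singular point. Suppose that this point has $b$ branches and completed local ring $\bc[\![t,y]\!]/(f)$, where $f$ is monic of degree $m\ge2$ in $y$. Let $n\ge m$ be an integer such that all roots of $f$ have valuation at least $n/m$. For a planar singularity one can always take $m$ to be the multiplicity and $n=m$. If $b=1$, one can take $n$ to be the first characteristic exponent.

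\begin{cor}\label{jac}
Let $\overline J$ be the compactified Jacobian of $\Gamma$, and put $\nu=2(n-\lceil n/m\rceil)$, so that $\nu\ge 2m-2$. Then
$$
\pi_1(\overline J)\cong\bz^{b-1},\qquad \pi_i(\overline J)\cong\pi_{i+1}(\SU(m))\quad\text{for }2\le i<\nu.
$$
If $b=1$, then in degrees $<\nu$ the integral homology of $\overline J$ is free, and its ranks are the coefficients of $\prod_{j=1}^{m-1}(1-q^{2j})^{-1}$.
\end{cor}

Kazhdan and Lusztig \cite{KL} proved that $\xx_\gamma$ is connected for topologically nilpotent regular semisimple $\gamma$, and a theorem of Horrocks \cite{H} on fixed loci of additive groups controls the algebraic fundamental group. In higher degrees, Goresky, Kottwitz and MacPherson \cite{GKM1} conjectured that the homology is pure. They proved this for equivalued elements \cite{GKM2} by constructing pavings, extending work of Lusztig and Smelt \cite{LS}. Piontkowski \cite{Pi} paved $\overline J$ for several further types of unibranch singularities, confirming in those cases the conjecture of van Straten and Warmt that its odd Betti numbers vanish. We know of no earlier result that covers all $\gamma$ in a range of degrees growing with $d$.

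Theorem \ref{main} finds the optimal stable range as a function of $G$ and $d$. It proves the two conjectures just mentioned only within that range, and says nothing about them in higher degrees.

As in \cite{LS,GKM2}, we intersect $\xx_\gamma$ with Iwahori orbits and use the Moy--Prasad filtration. For general $\gamma$ we cannot describe these intersections. We count their equations instead, together with the coordinates that do not occur in them. A pairing of roots shows that the two counts compensate for each other, and Morse theory in the style of \cite{AF,AG} turns this into a connectivity bound.

\section{Proof of the theorem}

We first fix notation. Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup. Let $\kt$ be the Lie algebra of $T$, and let $\Phi$ be the root system. An \emph{affine root} is a function $a=\alpha+j$ on $X_*(T)\otimes\mathbf R$, with $\alpha\in\Phi$ and $j\in\bz$. We write $\dot a=\alpha$ for its gradient, $\kg_a=t^j\kg_\alpha$ for its root space, and $u_a:\mathbf G_a\to G(F)$ for its root subgroup. Let
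$$
C=\{x\mid 0<\alpha(x)<1\text{ for all }\alpha>0\}
$$
be the open fundamental alcove, and let $I$ be its Iwahori subgroup.

For a point $x$ and a real number $r$, let $\kg_{x,r}$ be the $t$-adically completed sum of the $\kg_a$ with $a(x)\ge r$ and the $t^j\kt$ with $j\ge r$. Define $\kg_{x,r+}$ in the same way with strict inequalities. The map $\Ad(u_a(c))-1$ shifts weights by positive multiples of $a$. Hence
\begin{equation}\label{comm}
\big(\Ad(u_a(c))-1\big)\,\kg_{x,r}\subset\kg_{x,\,r+a(x)}\qquad\text{if }a(x)>0.
\end{equation}

From now on $x$ is a point of $C$. We may assume that $P$ is the parahoric subgroup of a point $y$ in the closure of $C$, so that $\mathrm{Lie}(P)=\kg_{y,0}$. We use the Bruhat decomposition in the following form (see \cite{Ku} over $\bc$ and \cite{F} in general). The $I$-orbits $S_z\subset\xx$ are indexed by the points $z$ in the orbit of $y$ under the affine Weyl group. Choose $\dot w\in G(F)$ representing an element that sends $y$ to $z$, so that $\Ad(\dot w)\mathrm{Lie}(P)=\kg_{z,0}$. Put
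$$
\Inv(z)=\{a\mid a(x)>0>a(z)\},\qquad N(z)=|\Inv(z)|.
$$
Then the map
\begin{equation}\label{coord}
\ba^{N(z)}\longrightarrow S_z,\qquad (c_a)\longmapsto\Big(\prod_{a\in\Inv(z)}u_a(c_a)\Big)\dot wP,
\end{equation}
is an isomorphism, where the factors are written from left to right in decreasing order of $a(x)$. There are finitely many orbits of each dimension. The closure of an orbit is projective, and its boundary consists of orbits of smaller dimension.

For $\theta\in\Phi$ and $r>0$, define
$$
\Sigma_\theta=\{\beta\in\Phi\mid\theta-\beta\in\Phi\},
$$
$$
\nu(x,r)=\lceil r\rceil+\min_{\theta\in\Phi}\#\big\{a\;\big|\;\dot a\in\Sigma_\theta\cup\{\theta\},\ 0<a(x)<r\big\}.
$$
We shall deduce Theorem \ref{main} from the following statement.

\begin{thm}\label{frac}
Let $x\in C$, $r>0$ and $\gamma\in\kg_{x,r}$. Then assertions (i) and (ii) of Theorem \ref{main} hold with $\nu=\nu(x,r)$.
\end{thm}

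The proof rests on three lemmas. The first is a variant of the classical argument for the Lefschetz hyperplane theorem; compare \cite{AF,AG} and \cite[\S7]{M}.

\begin{lem}\label{morse}
Let $Y$ be a projective variety over $k$, possibly reducible, and let $A\subset Y$ be closed. Suppose that
$$
U=Y\setminus A\cong\ba^\lambda\times(\ba^\mu\setminus Z),
$$
where $Z$ is the common zero locus of polynomials $f_1,\dots,f_e$ and $e\ge1$. Then $H^i_c(U,\ql)=0$ for $i\le2\lambda+\mu-e$. If $k=\bc$, the pair $(Y,A)$ is $(2\lambda+\mu-e)$-connected.
\end{lem}

\begin{proof}
We may assume that $U$ is not empty. The variety $V=\ba^\mu\setminus Z$ is covered by the $e$ open sets $\{f_j\ne0\}$, and all their intersections are affine. By Artin vanishing and the Mayer--Vietoris spectral sequence, $H^j(U,\ql)=H^j(V,\ql)$ is zero for $j>\mu+e-1$. Since $U$ is smooth of dimension $\lambda+\mu$, Poincar\'e duality gives the first assertion.

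Now let $k=\bc$, and write $f=(f_1,\dots,f_e)$. Consider on $V$ the function
$$
\psi(p)=|p|^2-\log|f(p)|^2+L(p),
$$
where $L$ is a real linear form. By Sard's theorem, $\psi$ is a Morse function for generic $L$. It is proper and bounded below, because $|f|$ has polynomial growth.

Let $p$ be a critical point, with Hessian form $Q$. The complex subspace
$$
K=\{v\in\bc^\mu\mid df_p(v)\in\bc f(p)\}
$$
has codimension $\kappa\le e-1$. The Levi form of $\log|f|^2$ at $p$ is
$$
v\longmapsto\frac{|df_p(v)|^2|f(p)|^2-|\langle df_p(v),f(p)\rangle|^2}{|f(p)|^4},
$$
which vanishes on $K$. Hence $Q(v)+Q(\sqrt{-1}\,v)=4|v|^2$ for $v\in K$. Suppose that $Q$ is negative definite on a real subspace $W$. Then $W\cap K$ contains no complex line, so its real dimension is at most $\mu-\kappa$. It follows that
$$
\dim_{\mathbf R}W\le(\mu-\kappa)+2\kappa\le\mu+e-1.
$$

The function $\varphi(w,p)=|w|^2+\psi(p)$ on $U$ is again a proper Morse function that is bounded below, and it has the same indices as $\psi$. So every critical point of $-\varphi$ has index at least
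$$
2(\lambda+\mu)-(\mu+e-1)=2\lambda+\mu-e+1.
$$
For a regular value $R$, put $Y_R=A\cup\{\varphi\ge R\}$. Apply Morse theory to $-\varphi$ on the compact manifold with boundary $\{\varphi\le R\}$. It shows that $(Y,Y_R)$ is $(2\lambda+\mu-e)$-connected.

The pair $(Y,A)$ can be triangulated, so some open neighborhood $\Omega$ of $A$ has a strong deformation retraction onto $A$. Since $Y\setminus\Omega$ is a compact subset of $U$, we have $Y_R\subset\Omega$ for large $R$. A map $(D^i,\partial D^i)\to(Y,A)$ with $i\le2\lambda+\mu-e$ can thus be deformed, relative to the boundary, first into $\Omega$ and then into $A$.
\end{proof}

Fix $\gamma\in\kg_{x,r}$ and an orbit $S_z$. We split $\Inv(z)$ into
$$
\Low(z)=\{a\in\Inv(z)\mid a(x)<r\},\qquad \Eq(z)=\{a\in\Inv(z)\mid a(x)\ge r\}.
$$
When $\Eq(z)$ is not empty, choose $a_0\in\Inv(z)$ with $s=a_0(x)$ as large as possible. Then $s\ge r$, and we put
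$$
\Top(z)=\{a\in\Inv(z)\mid a(x)>s-r\}.
$$
This set may meet both $\Low(z)$ and $\Eq(z)$.

\begin{lem}\label{cell}
If $\Eq(z)$ is empty, then $S_z\subset\xx_\gamma$. Otherwise $S_z\setminus\xx_\gamma\cong\ba^\lambda\times(\ba^\mu\setminus Z)$, where $Z$ is defined by $e\ge1$ equations and
$$
2\lambda+\mu-e=|\Top(z)|+|\Low(z)|.
$$
\end{lem}

\begin{proof}
Let $u$ be the product in (\ref{coord}). By (\ref{comm}), the element $\Ad(u^{-1})\gamma$ lies in $\kg_{x,r}$. The point $u\dot wP$ belongs to $\xx_\gamma$ exactly when this element has zero image in
\begin{equation}\label{target}
\kg_{x,r}/(\kg_{x,r}\cap\kg_{z,0})=\bigoplus_{a\in\Eq(z)}\kg_a.
\end{equation}
This is a system of $e=|\Eq(z)|$ polynomial equations in the $c_a$, which proves the first assertion.

Suppose that $e\ge1$. By the maximality of $s$ we have $\kg_{x,s+}\subset\kg_{z,0}$, so $\kg_{x,s+}$ maps to zero in (\ref{target}). The factors of $u$ indexed by $\Top(z)$ stand on the left. Write $u=u'u''$, where $u'$ is their product. By (\ref{comm}), we have $\Ad(u'^{-1})\gamma\equiv\gamma$ modulo $\kg_{x,s+}$, and $\kg_{x,s+}$ is stable under $u''$. Therefore
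$$
\Ad(u^{-1})\gamma\equiv\Ad(u''^{-1})\gamma\pmod{\kg_{x,s+}}.
$$
So the equations do not involve the coordinates indexed by $\Top(z)$. Take $\lambda=|\Top(z)|$ and $\mu=N(z)-\lambda$. Then $2\lambda+\mu-e=\lambda+(N(z)-e)$, and $N(z)-e=|\Low(z)|$.
\end{proof}

\begin{lem}\label{count}
If $\Eq(z)$ is not empty, then $|\Top(z)|+|\Low(z)|\ge\nu(x,r)$.
\end{lem}

\begin{proof}
Put $\theta=\dot a_0$, and note that $\theta\notin\Sigma_\theta$. We count the roots of gradient $\theta$ and those with gradient in $\Sigma_\theta$ separately.

The $\lceil r\rceil$ roots $a_0-j$ with $0\le j<r$ are negative at $z$, and their values at $x$ exceed $s-r\ge0$. They therefore lie in $\Top(z)$. If $\dot a=\theta$ and $0<a(x)<r$, then $a=a_0-j$ for some $j>0$. Hence $a(z)<0$ and $a\in\Low(z)$.

Now let $\dot a\in\Sigma_\theta$ and $0<a(x)<r$. If $a(z)<0$, then $a\in\Low(z)$. If $a(z)\ge0$, consider $a'=a_0-a$. It is an affine root with gradient in $\Sigma_\theta$, and
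$$
a'(z)\le a_0(z)<0,\qquad a'(x)>s-r\ge0.
$$
Thus $a'\in\Top(z)$. Sending $a$ to $a$ in the first case and to $a'$ in the second defines an injection into the disjoint union of $\Low(z)$ and $\Top(z)$. Adding the two counts gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
Number the orbits $S_1,S_2,\dots$ in order of increasing dimension. Each union $Y_j=S_1\cup\dots\cup S_j$ is then projective; let $Y_0$ be empty. For fixed $n$, consider the closed subvarieties
$$
A_j=(\xx_\gamma\cap Y_n)\cup Y_j\qquad(0\le j\le n).
$$
They increase from $\xx_\gamma\cap Y_n$ to $Y_n$, and $A_j\setminus A_{j-1}=S_j\setminus\xx_\gamma$.

Put $\nu=\nu(x,r)$. By Lemmas \ref{morse}, \ref{cell} and \ref{count}, we have $H_c^i(A_j\setminus A_{j-1},\ql)=0$ for $i\le\nu$, and over $\bc$ each pair $(A_j,A_{j-1})$ is $\nu$-connected.

It follows that $H^i(Y_n,\ql)\to H^i(\xx_\gamma\cap Y_n,\ql)$ is bijective for $i<\nu$ and injective for $i=\nu$. Taking duals and the direct limit over $n$ gives (ii). Over $\bc$, the pair $(Y_n,\xx_\gamma\cap Y_n)$ is $\nu$-connected. Every compact subset of $\xx$ lies in some $Y_n$, so (i) follows.
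\end{proof}

The dual Coxeter number enters through the size of $\Sigma_\theta$.

\begin{lem}\label{roots}
We have $|\Sigma_\theta|\ge2h^\vee-4$ for every root $\theta$. If $\theta$ is long, equality holds and $\Sigma_\theta=\{\beta\mid\langle\beta,\theta^\vee\rangle=1\}$.
\end{lem}

\begin{proof}
Let $\theta$ be long, so that $|\langle\beta,\theta^\vee\rangle|\le1$ for $\beta\ne\pm\theta$. If $\beta\in\Sigma_\theta$, then the pairings of $\beta$ and $\theta-\beta$ with $\theta^\vee$ add up to $2$, so both equal $1$. Conversely, if $\langle\beta,\theta^\vee\rangle=1$, then $\theta-\beta=-s_\theta\beta$ is a root. To count these roots we may take $\theta$ to be the highest root. Then
$$
2(h^\vee-1)=\sum_{\beta>0}\langle\beta,\theta^\vee\rangle=2+|\Sigma_\theta|.
$$

For a short root $\theta$, a direct count in the standard realizations gives
$$
\begin{array}{c|cccc}
 &B_n&C_n&F_4&G_2\\ \hline
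|\Sigma_\theta|&4n-4&4n-4&20&6\\
2h^\vee-4&4n-6&2n-2&14&4
\end{array}
$$
which proves the inequality in the remaining cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every element of $\kg$ lies in a Borel subalgebra \cite[14.25]{B}. After conjugating by $G(k)$, we may therefore assume that $\gamma\in t^d\mathrm{Lie}(I)=\kg_{x,d}$. No root takes an integral value at $x$, so for each gradient there are exactly $d$ affine roots $a$ with $0<a(x)<d$. By Lemma \ref{roots},
$$
\nu(x,d)=d+d(2h^\vee-3)=2d(h^\vee-1)=\nu.
$$
Parts (i) and (ii) now follow from Theorem \ref{frac}.

For (iii), take $y=x$ and $r=d$. After conjugation, $\gamma\equiv t^d\sigma$ modulo $\kg_{x,d+}$ for a regular element $\sigma\in\kt$.

We first show that $S_z\cap\xx_\gamma$ is an affine space of dimension $|\Low(z)|$; this is a special case of \cite{GKM2}. Each element of $\Eq(z)$ has the form $a+d$ with $a\in\Inv(z)$. The component of $\Ad(u^{-1})\gamma$ in $\kg_{a+d}$ is a non-zero multiple of $\dot a(\sigma)c_a$, plus a polynomial in the $c_{a'}$ with $a'(x)<a(x)$. The equations can thus be solved successively for $|\Eq(z)|$ of the coordinates, which proves the claim. Consequently $H_\nu(\xx_\gamma,\bz)$ is free on the set of $z$ with $|\Low(z)|=\nu/2$, while $H_\nu(\xx,\bz)$ is free on the finite set of $z$ with $N(z)=\nu/2$.

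Suppose that $\Eq(z)$ is not empty. If $\Inv(z)$ has $j$ elements of a given gradient, then $\min(j,d)$ of them lie in $\Low(z)$, and at most $\min(j,d)$ lie in $\Top(z)$. So $|\Low(z)|\ge|\Top(z)|$, and Lemma \ref{count} gives
\begin{equation}\label{half}
N(z)>|\Low(z)|\ge\nu/2.
\end{equation}
In particular, every $z$ with $N(z)=\nu/2$ has $\Eq(z)$ empty, and hence $|\Low(z)|=\nu/2$. It now suffices to find a point $z$ with $N(z)=\nu/2+1$ and $\Eq(z)$ non-empty. Indeed, (\ref{half}) then forces $|\Low(z)|=\nu/2$, so that $H_\nu(\xx_\gamma,\bz)$ has larger rank than $H_\nu(\xx,\bz)$.

Let $\alpha$ be a long simple root, put $a=\alpha+d$, and let $s_a$ be the reflection in the wall $a=0$. The number of walls between $C$ and $s_aC$ is the number of affine roots $a'$ with
$$
0<a'(x)<\langle\dot a',\alpha^\vee\rangle\,a(x).
$$
This number does not depend on $x\in C$. Choose $x$ so close to the wall $\alpha=0$ that $\alpha(x)$ is smaller than the fractional part of $\beta(x)$ for all roots $\beta\ne\alpha$. The gradient $\alpha$ then contributes $2d+1$ roots, and each gradient in $\Sigma_\alpha$ contributes $d$. By Lemma \ref{roots} the total is $\nu+1$.

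Take a minimal gallery $C=C_0,\dots,C_{\nu+1}=s_aC$. It crosses the wall $a=0$ between two alcoves $C_j$ and $C_{j+1}=s_aC_j$. The distance from $C$ to $C_j$ equals the distance from $s_aC$ to $C_{j+1}$, so $j=\nu-j$. Let $z$ be the point of $C_{j+1}$ in the orbit of $x$. Then $N(z)=\nu/2+1$ and $a\in\Eq(z)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jac}]
Put $E=F[y]/(f)$, and let $\gamma$ be multiplication by $y$ on $E$. The $\gamma$-stable lattices in $E$ form an affine Springer fiber for $\mathrm{GL}_m$. The group $E^\times$ acts transitively on the possible relative indices of lattices, so the parts of fixed index are all isomorphic. Each part is the fiber $\xx_\gamma$ in the affine Grassmannian $\xx$ of $\SL_m$, once we subtract from $\gamma$ the scalar $\mathrm{tr}(\gamma)/m$. A group $\Lambda\cong\bz^{b-1}$ acts freely and properly discontinuously on $\xx_\gamma$ \cite{KL}, and $\Lambda\backslash\xx_\gamma$ is homeomorphic to $\overline J$ \cite{L}.

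We construct a chain of lattices adapted to $\gamma$. Let $g=\gcd(m,n)$, and write $m=gm'$ and $n=gn'$. Define
$$
v\Big(\sum_{i<m}\xi_iy^i\Big)=\min_i\big(\val(\xi_i)+in/m\big),\qquad E_j=\{v\ge j/m'\}\quad(j\in\bz).
$$
The hypothesis on the roots of $f$ gives $\gamma E_j\subset E_{j+n'}$. The quotients $\overline E_j=E_j/E_{j+1}$ have dimension $g$, and $t$ identifies $\overline E_j$ with $\overline E_{j+m'}$. So $\gamma$ induces a cycle of maps
$$
\overline E_0\to\overline E_{n'}\to\dots\to\overline E_{m'n'}\cong\overline E_0,
$$
which passes through every class of indices modulo $m'$. All these maps except possibly the last are bijective, since they send the class of $y^i$ to that of $y^{i+1}$ with $i+1<m$. Choose a complete flag in $\overline E_0$ that is stable under the composite, and transport it along the bijections. This refines $(E_j)$ to a complete chain $(L_i)$ with $tL_i=L_{i+m}$ and $\gamma L_i\subset L_{i+n}$. In a basis adapted to the chain, the traceless part of $\gamma$ lies in $\kg_{x,n/m}$, where $x$ is the barycenter of $C$.

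Next we bound $\nu(x,n/m)$. For $\theta=e_i-e_j$, the set $\Sigma_\theta\cup\{\theta\}$ is the union of the families $\{e_i-e_l\mid l\ne i\}$ and $\{e_l-e_j\mid l\ne j\}$, which have only $\theta$ in common. On the affine roots with gradient in either family, $m\,a(x)$ takes each integer value not divisible by $m$ exactly once. So each family gives $n-\lceil n/m\rceil$ roots with $0<a(x)<n/m$. At most $\lceil n/m\rceil$ roots are counted twice. Hence
$$
\nu(x,n/m)\ge2(n-\lceil n/m\rceil)=\nu,
$$
and $(\xx,\xx_\gamma)$ is $\nu$-connected by Theorem \ref{frac}.

The space $\xx$ is homotopy equivalent to the loop space $\Omega\SU(m)$ \cite[Chapter 8]{PS}. This loop space is simply connected, and its homology is free with Poincar\'e series $\prod_{j=1}^{m-1}(1-q^{2j})^{-1}$ \cite{Bt}. As $\nu\ge2$, the space $\xx_\gamma$ is simply connected, so it is the universal cover of $\overline J$. All the assertions follow.
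\end{proof}

\begin{rem}
The bound is also attained by many elements that are not equivalued. Work over a finite field of large characteristic, with $\xx$ the affine Grassmannian of $\SL_m$. Let $\gamma=\mathrm{diag}(\gamma_1,\gamma_2)\in t^d\kg(\co)$ be regular semisimple, with $\gamma_1$ of size one. Suppose that, modulo $t$, the scalar $t^{-d}\gamma_1$ is not an eigenvalue of $t^{-d}\gamma_2$. The resultant of the two characteristic polynomials then has valuation $d(m-1)=\nu/2$.

Let $\Lambda$ be the lattice of translations acting on $\xx_\gamma$. The decomposition of $\gamma$ defines a non-trivial sign character of $\Lambda$, and so a local system $\mathcal L$ on $\Lambda\backslash\xx_\gamma$. By the geometric fundamental lemma \cite[Theorem 1]{C}, the cohomology of $\mathcal L$ is that of a non-empty projective variety shifted by $\nu$, up to a Tate twist. In particular it is non-zero in degree $\nu$.

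The cohomology of $\Lambda$ with coefficients in a non-trivial character vanishes. By the Cartan--Leray spectral sequence, $\Lambda$ must therefore act non-trivially on $H_i(\xx_\gamma,\ql)$ for some $i\le\nu$. It acts trivially on $H_*(\xx,\ql)$, because $G(F)$ is generated by root subgroups. So the map in Theorem \ref{main}(ii) is not injective in degree $\nu$ for any such $\gamma$.
\end{rem}

\end{document}
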